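\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{auxremark}[equation]{Remark}
\newenvironment{remark}{\begin{auxremark}}{\hfill$\diamondsuit$\end{auxremark}}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dmu}{\,d\mu}
\newcommand{\op}[1]{\left\|#1\right\|_{\mathrm{op}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

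\title[Poincar\'e and coupling times.]{Poincar\'e inequalities and coupling times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a log-concave measure on $\R^n$ we show that the Poincar\'e inequality is equivalent to a matrix valued Lyapunov condition, to the exponential contraction of the synchronous coupling, and to exponential moments for a Markovian coupling time. The rates agree up to universal factors and the prefactors are at most linear in $n$. In particular the Langevin diffusion started from a typical point reaches equilibrium in total variation within a time $C_P\log n$, as it would under a logarithmic Sobolev inequality. Using the recent solution of the Kannan--Lov\'asz--Simonovits conjecture, we then estimate this mixing time from the eigenvalues $\sigma_1^2\geq\dots\geq\sigma_n^2$ of the covariance alone: it lies between $c\max_k\sigma_k^2\log(k+1)$ and $C\sum_k\sigma_k^2/k$. It is of exact order $\log n$ for every isotropic log-concave measure.
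\end{abstract}

\maketitle

\textit{Key words:} Poincar\'e inequalities, Lyapunov functions, couplings, hitting times, mixing times, log-concave measures.
\medskip

\textit{MSC 2020:} 26D10, 39B62, 47D07, 52A23, 60J60.
\bigskip

\section{Introduction.}\label{Intro}

Following \cite{BCG,BBCG}, Cattiaux, Guillin and Zitt \cite{CGZ} proved that, for a regular reversible diffusion with invariant measure $\mu=e^{-V}dx$, the Poincar\'e inequality, a Lyapunov condition and the exponential integrability of hitting times are equivalent. They used this to extend Bobkov's theorem \cite{Bob}, which says that the Poincar\'e constant $C_P$ of a log-concave measure on the line is of the order of its variance. The analogue of Bobkov's theorem in $\R^n$ is the conjecture of Kannan, Lov\'asz and Simonovits \cite{KLS}. It has just been proved \cite{BaKa,BKL,SZ}, so that the $\LL^2$ relaxation time of every log-concave measure is now known up to a universal factor.

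This does not say how long the process needs when it starts from a point. The pointwise estimates of \cite{CGZ} carry a factor $e^{V(x)/2}$, which is exponential in $n$ already for product measures. In the isotropic case, the Harnack inequality bounds the $\chi^2$ distance at time $s$ by $e^{Cn/s}$ for a typical starting point, and the Poincar\'e inequality then gives a mixing time $O(\sqrt n)$. The usual way to obtain $\log n$ is a logarithmic Sobolev inequality. A dimension free one has been announced for subgaussian log-concave measures \cite{OAI}, but in general there is none.

We shall see that the Poincar\'e inequality is enough. For every log-concave $\mu$, the relative entropy with respect to $\mu$ of the law at time $t$ satisfies
\begin{equation}\label{eqintro}
\int H\big(P_t(x,\cdot)\,|\,\mu\big)\,\mu(dx)\;\leq\;\frac e2\;n\,e^{-t/C_P}\qquad\textrm{for }t\geq C_P\,.
\end{equation}
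The resulting mixing time $C_P\log n$ is only twice the one of the standard Gaussian measure. The reason for \eqref{eqintro} is pathwise: two trajectories driven by the same Brownian motion approach each other exponentially fast, at a rate comparable to the spectral gap, even if $V$ is nowhere strictly convex.

Couplings are a classical way to bound a spectral gap from below, and we are concerned with the converse. On the line it is due to Chen and Wang \cite{CW}. In higher dimension, Burdzy and Kendall \cite{BK} showed that the natural couplings may miss the exact gap, already in a triangle, and for Markov chains all Markovian couplings can be exponentially slower than the chain \cite{KR}. Contraction of the synchronous coupling is known under various additional assumptions, see for instance \cite{BCJ,FGS,CFG}. Klartag and Lehec \cite{KLthin} used the derivative of a stochastic flow to prove the thin-shell bound, again going from the coupling to the inequality. To our knowledge, neither \eqref{eqintro} nor a converse with dimension free constants was known.
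\medskip

The equivalence is proved in Section \ref{secmain}. The argument is short and does not use \cite{BaKa,BKL,SZ}. In Section \ref{seccons} we derive estimates for arbitrary starting points and for hitting times, and remove the smoothness assumptions. Section \ref{seccov} contains the counterpart of Bobkov's theorem for total variation: every log-concave diffusion mixes in the same time as the Ornstein--Uhlenbeck process with the same covariance, up to a universal factor in the isotropic case and up to $\log\log n$ in general.

\section{Poincar\'e inequality and coupling times.}\label{secmain}

\subsection{The main result}
Let $\mu(dx)=e^{-V(x)}dx$ be a probability measure on $\R^n$. Unless otherwise stated we assume that
\begin{equation}\label{eqreg}
V \textrm{ is smooth and convex, and } A:=\nabla^2V \textrm{ is bounded.}
\end{equation}
No constant will depend on the bound for $A$. We write $|\cdot|$ for the Euclidean or Hilbert--Schmidt norm, and $\|\cdot\|_2$, $\langle\cdot,\cdot\rangle_\mu$ for the norm and scalar product of $\LL^2(\mu)$, whatever the target space. The Poincar\'e constant $C_P$ is the best constant in
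$$\Var_\mu(f)\leq C_P\int|\nabla f|^2\dmu\,.$$
It is finite by \cite{Bob}, and $\lambda=1/C_P$ is the spectral gap of $L=\Delta-\nabla V\cdot\nabla$. The associated semigroup is $P_t$. Consider the solutions of
$$dX^x_t=\sqrt2\,dB_t-\nabla V(X^x_t)\,dt\,,\qquad X_0^x=x\,,$$
with the same Brownian motion for all $x$. This is the synchronous coupling. The Jacobian matrix $J_t=J_t^x$ of $x\mapsto X_t^x$ solves $\partial_tJ_t=-A(X_t^x)J_t$, $J_0=\Id$, so that $\op{J_t}\leq1$.

It is useful to keep the case $n=1$ in mind. There $J_t$ is a positive number, $(P_tf)'=\E[J_t\,f'(X_t)]$, and $\lambda$ is the supremum of the $\alpha$ for which some $w>0$ satisfies $Lw-V''w\leq-\alpha w$ (see \cite{CW}). For $n\geq2$ the gap still controls $\E[J_t^{\mathsf T}\nabla f(X_t)]$. But $J_t$ is now a product of non commuting contractions, and this average could be small because of cancellations, without $J_t$ being small.
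\medskip

We measure the distance to equilibrium by
$$d_x(t)=\|P_t(x,\cdot)-\mu\|_{\mathrm{TV}}\,,\quad d(t)=\int d_x(t)\,\mu(dx)\,,\quad \cI(t)=\int H\big(P_t(x,\cdot)|\mu\big)\,\mu(dx)\,,$$
total variation being normalized to lie in $[0,1]$. These quantities are non-increasing in $t$. For the stationary process, $d(t)$ is the total variation distance between the law of $(X_0,X_t)$ and $\mu\otimes\mu$, and $\cI(t)$ is their relative entropy. Pinsker's inequality gives
\begin{equation}\label{eqpinsker}
d(t)^2\leq\int d_x(t)^2\,\mu(dx)\leq\tfrac12\,\cI(t)\,.
\end{equation}

For $\alpha>0$ we introduce the following statements.
\begin{enumerate}
\item[(H1)] There is a matrix Lyapunov function, i.e. a smooth field $W$ of symmetric matrices such that, $L$ acting entrywise,
$$W\geq\Id\quad\textrm{ and }\quad LW-AW-WA\leq-\alpha\,W\quad\textrm{ on }\R^n\,.$$
\item[(H2)] $\iint\E|X^x_t-X^y_t|^2\,\mu(dx)\mu(dy)=O(e^{-\alpha t})$ as $t\to+\infty$.
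\item[(H3)] $\cI(t)=O(e^{-\alpha t})$ as $t\to+\infty$.
\item[(H4)] There is a Markovian coupling (possibly inhomogeneous in time) of two copies of the process, started from $\mu\otimes\mu$, whose coupling time $T$ satisfies $\E(e^{\alpha T})<+\infty$.
\end{enumerate}

\begin{theorem}\label{thmmain}
Assume \eqref{eqreg}.
\begin{enumerate}
\item For every $\alpha<\lambda$, (H1) holds with $\int\tr W\dmu\leq n\lambda/(\lambda-\alpha)$.
\item For all $t\geq0$,
$$\iint\E|X^x_t-X^y_t|^2\,\mu(dx)\mu(dy)\leq2n\,C_P\,e^{-t/C_P}\,.$$
\item For all $t\geq 0$ and $s>0$,
$$\cI(t+s)\leq\frac{n\,C_P}{2s}\,e^{-t/C_P}\,.$$
\item There is a Markovian coupling started from $\mu\otimes\mu$ such that for all $t\geq 0$,
$$\P(T>t)\leq2\sqrt n\;e^{-t/(8C_P)}\,.$$
\item Conversely, each of (H1), (H2), (H3) implies $C_P\leq2/\alpha$, and (H4) implies $C_P\leq1/\alpha$.
\end{enumerate}
\end{theorem}

Taking $s=C_P$ in (3) gives \eqref{eqintro}. We comment on the statement before proving it.

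\begin{remark}[Contraction in an adapted metric]\label{remmetric}
Under (H1), It\^o's formula shows that $e^{\alpha t}\langle W(X_t^x)J_t\xi,J_t\xi\rangle$ is a non-negative local supermartingale for every $\xi\in\R^n$. Hence
\begin{equation}\label{eqsuper}
\E\big[J_t^{\mathsf T}\,W(X_t^x)\,J_t\big]\leq e^{-\alpha t}\,W(x)\,.
\end{equation}
Let $d_W$ be the Riemannian distance defined by $W$, which dominates the Euclidean one. Integrating \eqref{eqsuper} along curves with constant speed we get
$$\E\,d_W(X_t^x,X_t^y)^2\leq e^{-\alpha t}\,d_W(x,y)^2\qquad\textrm{for all }x,y\,.$$
With $W=\Id$ this is the contraction under the Bakry--\'Emery condition $A\geq\frac\alpha2\,\Id$. Thus every log-concave measure enjoys this contraction in a suitable metric, for every $\alpha<\lambda$. Matrix weights were used in \cite{ABJ} to give sufficient conditions for a spectral gap. The point here is that (H1) is also necessary.
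\end{remark}

\begin{remark}[Constants]\label{remconst}
The supremum $\alpha^*$ of the admissible rates in (H1) satisfies $\lambda\leq\alpha^*\leq2\lambda$, and both bounds are attained. For the standard Gaussian measure, $W=\Id$ gives $\alpha^*=2=2\lambda$. For the logistic law on the line, $V'(x)=\tanh(x/2)$, multiplication by $e^{-V/2}$ transforms $-L+V''$ into $-\partial^2+\frac14$ and $-L+2V''$ into $-\partial^2+\frac14+V''$. The spectrum starts at $\frac14$ in both cases. The first fact gives $\lambda=\frac14$, and the second one forbids a positive supersolution for $\alpha>\frac14$.
\end{remark}

\subsection{Proof of the main theorem}
For a vector field $v$ and a field $\rho$ of symmetric matrices, set
$$Q_tv(x)=\E\big[J_t^{\mathsf T}v(X_t^x)\big]\,,\qquad S_t\rho(x)=\E\big[J_t^{\mathsf T}\rho(X_t^x)\,J_t\big]\,.$$
Both define contractions of $\LL^2(\mu)$, since $\op{J_t}\leq1$.

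\begin{lemma}\label{lemFK}
$Q_t$ and $S_t$ are the self-adjoint semigroups generated by $v\mapsto Lv-Av$ and $\cL\rho=L\rho-A\rho-\rho A$. The form domains are the Sobolev spaces $H^1(\mu)$, and the quadratic form of $-\cL$ is
$$\cE(\rho)=\int\big(|\nabla\rho|^2+2\tr(\rho A\rho)\big)\dmu\,.$$
\end{lemma}
\begin{proof}
Both operators are bounded symmetric perturbations of $L$. Let $J_{s,t}=J_tJ_s^{-1}$, so that $\partial_sJ_{s,t}=J_{s,t}A(X_s)$. Integrate the derivative of $s\mapsto J_{s,t}^{\mathsf T}\rho(X_t)J_{s,t}$ over $[0,t]$ and use the Markov property. This gives
$$S_t\rho=P_t\rho-\int_0^tP_s\big(A\,S_{t-s}\rho+S_{t-s}\rho\,A\big)\,ds\,.$$
This is Duhamel's equation for $e^{t\cL}\rho$, whose solution is unique by Gronwall's lemma. The proof for $Q_t$ is the same.
\end{proof}

The next lemma says that the Witten Laplacian has the same gap on all vector fields as on gradients. Results of this kind go back to \cite{Hel,Joh}, and to \cite{GS} for convex domains. We include a proof.

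\begin{lemma}\label{lemhodge}
For every vector field $v\in H^1(\mu)$,
$$\int|v|^2\dmu\leq C_P\int\big(|\nabla v|^2+\langle Av,v\rangle\big)\dmu\,.$$
\end{lemma}
\begin{proof}
We have to show that $\|Q_t\|\leq e^{-\lambda t}$. Let $\mathcal G$ be the closure in $\LL^2(\mu)$ of the gradients of Lipschitz $C^1$ functions. For such a function $Q_t\nabla f=\nabla P_tf$, so $\mathcal G$ is invariant. The spectral theorem for $L$ gives $\|\nabla P_tf\|_2\leq e^{-\lambda t}\|\nabla f\|_2$, which is the desired bound on $\mathcal G$.

By symmetry $\mathcal G^\perp$ is invariant too. Constant fields are gradients, so that if $w\in\mathcal G^\perp$, then $w_t=Q_tw$ has mean zero for all $t$. Since $A\geq0$, the Poincar\'e inequality for the coordinates of $w_t$ yields
$$\frac d{dt}\|w_t\|_2^2\leq-2\int|\nabla w_t|^2\dmu\leq-2\lambda\,\|w_t\|_2^2\,.\qedhere$$
\end{proof}

Now apply Lemma \ref{lemhodge} to each column of a matrix field $\rho$ and sum. We obtain
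\begin{equation}\label{eqmatrixgap}
\|\rho\|_2^2\leq C_P\int\big(|\nabla\rho|^2+\tr(\rho A\rho)\big)\dmu\leq C_P\,\cE(\rho)\,,
\end{equation}
that is, $\|S_t\|\leq e^{-\lambda t}$. This is the key observation, because $S_t$, unlike $Q_t$, preserves positivity and allows no cancellation. Indeed
$$Z(t):=\int\E|J_t^x|^2\,\mu(dx)=\langle\Id,S_t\Id\rangle_\mu=\|S_{t/2}\,\Id\|_2^2\,,$$
and therefore
\begin{equation}\label{eqZ}
Z(t+h)\leq e^{-\lambda h}Z(t)\,,\qquad Z(t)\leq n\,e^{-\lambda t}\,.
\end{equation}
The first four items all follow from this estimate.
\medskip

\textit{Poincar\'e $\Rightarrow$ (H1).} Think of $|J_t\xi|^2$ as the probability that the unit tangent vector $\xi$ is still alive at time $t$. The analogue of the Lyapunov function $\E_x(e^{\alpha T_U})$ of \cite{CGZ} is then
$$W=\Id+\alpha\int_0^\infty e^{\alpha t}\,S_t\Id\;dt=\Id+\alpha\,(-\cL-\alpha)^{-1}\Id\,.$$
The integral converges in $\LL^2(\mu)$ for $\alpha<\lambda$, and $W\geq\Id$. By \eqref{eqZ}, $\int\tr W\dmu\leq n+n\alpha/(\lambda-\alpha)$. Since $\cL\,\Id=-2A$, we have $(\cL+\alpha)W=-2A$. This is an elliptic system with smooth coefficients, so $W$ is smooth, and (H1) holds because $A\geq0$.
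\medskip

\textit{Poincar\'e $\Rightarrow$ (H2).} Fix the Brownian path and let $m_t=\int X_t^x\,\mu(dx)$. Apply the Poincar\'e inequality to the coordinates of the Lipschitz map $x\mapsto X_t^x$, and then take the expectation:
\begin{equation}\label{eqcloud}
\E\int|X_t^x-m_t|^2\,\mu(dx)\leq C_P\,Z(t)\,.
\end{equation}
The double integral in (2) is twice the left hand side.
\medskip

\textit{(H2) $\Rightarrow$ (H3).} When $V$ is convex, $H(\nu P_s|\mu)\leq W_2^2(\nu,\mu)/(4s)$ for every probability measure $\nu$, where $W_2$ is the quadratic Wasserstein distance (see \cite{BGL01}). We use this with $\nu=P_t(x,\cdot)$. If $Y$ has law $\mu$ and is independent of $B$, then $(X_t^x,X_t^Y)$ is a coupling of $\nu$ and $\mu$. Thus
$$\cI(t+s)\leq\frac1{4s}\iint\E|X^x_t-X^y_t|^2\,\mu(dx)\mu(dy)\,.$$
Together with \eqref{eqcloud} this gives
\begin{equation}\label{eqIZ}
\cI(t+s)\leq\frac{C_P}{2s}\,Z(t)\,,
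\end{equation}
and (3) follows from \eqref{eqZ}.
\medskip

\textit{Poincar\'e $\Rightarrow$ (H4).} By scaling we may take $C_P=1$. Cut the time axis into consecutive blocks of lengths $2^j$, $j\geq1$, so that block $j$ ends at $t_j=2^{j+1}-2$. In each block the two copies $Y,Y'$ are coupled synchronously, except during the last unit of time, when we use the reflection coupling of \cite{LR}. Once they have met they stay together.

At the beginning of block $j$ the copies are not independent, but each has law $\mu$ and the pair is independent of the future noise. Let $r$ be their distance after the synchronous phase, whose length is $h=2^j-1$. Comparing both copies with the same random point $m_h$, we get $\E r^2\leq4Z(h)$ from \eqref{eqcloud}. During the reflection phase, convexity of $V$ gives $d|Y-Y'|\leq2\sqrt2\,d\beta$ until the copies meet, where $\beta$ is a real Brownian motion. By the reflection principle, they fail to meet with conditional probability at most $r/(2\sqrt\pi)$. Hence
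$$\P(T>t_j)\leq\sqrt{Z(2^j-1)/\pi}\,.$$
If $t_j\leq t<t_{j+1}$ then $2^j-1\geq t/4-1/2$, and $\P(T>t)\leq\sqrt n\,e^{-t/8}$ by \eqref{eqZ}. For $t<t_1=2$ the bound in (4) exceeds $1$.
\medskip

\textit{The converse implications.} Smooth compactly supported functions $f$ with $\int f\dmu=0$ are dense among the centered functions. If $\langle f,P_tf\rangle_\mu=O(e^{-\beta t})$ for each of them, their spectral measures do not charge $[0,\beta)$, and so $\lambda\geq\beta$.

We always have $\langle f,P_tf\rangle_\mu\leq2\|f\|_\infty^2\,d(t)$. Under (H3), hence under (H2), $d(t)=O(e^{-\alpha t/2})$ by \eqref{eqpinsker}. Under (H4), $d(t)\leq\P(T>t)=O(e^{-\alpha t})$, because the second copy is independent of the initial position of the first. Finally, under (H1), \eqref{eqsuper} gives
$$|\nabla P_tf|(x)\leq\|\nabla f\|_\infty\,e^{-\alpha t/2}\sqrt{\tr W(x)}\,.$$
The oscillation of $P_tf$ on a ball containing the support of $f$ is thus $O(e^{-\alpha t/2})$. So is $\langle f,P_tf\rangle_\mu$, since $f$ is centered. This proves (5) and ends the proof of the theorem.\qed

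\section{Some consequences.}\label{seccons}

\subsection{Arbitrary starting points and hitting times}
Let $T_0\geq0$ be any time such that
\begin{equation}\label{eqT0}
\cI(T_0+t)\leq e^{-t/C_P}\qquad\textrm{for all }t\geq0\,.
\end{equation}
According to Theorem \ref{thmmain} we may take $T_0=C_P(1+\log n)$. A dimension free choice will be given in the next section. For an open set $U$, let $T_U=\inf\{t>0\,;\,X_t\in U\}$.

\begin{proposition}\label{propall}
Assume \eqref{eqreg} and \eqref{eqT0}. There is a set $G$ with $\mu(G)\geq1/2$ such that, with
$$\tau(x)=T_0+2\,C_P+4\sqrt{C_P}\,\dist(x,G)\,,$$
we have for all $x\in\R^n$, all $t\geq0$ and all open sets $U$,
$$d_x(\tau(x)+t)\leq2\,e^{-t/(11C_P)}\,,\qquad \P_x\big(T_U>\tau(x)+t\big)\leq3\,e^{-\mu(U)\,t/(12C_P)}\,.$$
Moreover $\int\tau\dmu\leq T_0+8\,C_P$.
\end{proposition}

The same delay $\tau(x)$ works for all targets $U$, even those depending on $x$. It takes the place of the factor $e^{V(x)/2}$ in \cite[Section 3]{CGZ}.

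\begin{proof}
Take $C_P=1$. For $j\geq1$ let $g_j(z)=d_z(T_0+j)$, so that $\int g_j^2\dmu\leq\frac12e^{-j}$. The function $\Psi=\sum_{j\geq1}e^{j/2}P_j(g_j^2)$ has integral less than $1$, hence $G=\{\Psi\leq2\}$ has measure at least $1/2$. Wang's Harnack inequality \cite[Theorem 5.6.1]{BGL} states that, for $g\geq0$,
$$(P_sg(x))^2\leq P_s(g^2)(y)\,e^{|x-y|^2/(2s)}\,.$$
Put $D=\dist(x,G)$. Taking the infimum over $y\in G$ we get
$$d_x(T_0+2j)\leq P_jg_j(x)\leq\sqrt2\,\exp\Big(-\frac j4+\frac{D^2}{4j}\Big)\,.$$
Choose $j=\lfloor2D+t/2\rfloor+1$. Then $T_0+2j\leq\tau(x)+t$, and the right hand side is at most $\sqrt2\,e^{-3j/16}\leq2e^{-t/11}$.

If $f$ vanishes on a set $F$ then $\Var_\mu(f)\geq\mu(F)\int f^2\dmu$. For compact $F\subset U$, the semigroup killed on $F$ therefore has norm at most $e^{-\mu(F)t}$, and letting $F$ increase to $U$ gives $\P_\mu(T_U>t)\leq e^{-\mu(U)t}$. With $\beta=\mu(U)/12$, the Markov property yields
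$$\P_x(T_U>\tau(x)+t)\leq d_x(\tau(x)+11\beta t)+\P_\mu\big(T_U>(1-11\beta)t\big)\leq3e^{-\beta t}\,.$$
The same lower bound for the variance gives $\int\dist(\cdot,G)^2\dmu\leq2$, whence the last claim.
\end{proof}

\begin{remark}
The linear growth of $\tau$ cannot be avoided. For a product of logistic laws the drift of each coordinate is bounded by $1$. Started from $(R,0,\dots,0)$ with $R$ large, the process is still far from equilibrium at time $R/2$.
\end{remark}

\subsection{General log-concave measures}\label{subsecgeneral}
Let now $\mu$ be any log-concave probability measure with a density. The Dirichlet form $\int|\nabla f|^2\dmu$ still defines a reversible diffusion. It is the reflected Brownian motion when $\mu$ is uniform on a convex body. Ambrosio, Savar\'e and Zambotti \cite{ASZ} proved that if log-concave measures converge weakly to $\mu$, then the finite dimensional distributions of the corresponding stationary processes converge too.

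We apply this to the convolution $\mu_\varepsilon$ of $\mu$ with the Gaussian law of covariance $\varepsilon\,\Id$. It satisfies \eqref{eqreg} with $0\leq A\leq\varepsilon^{-1}\Id$, and
$$C_P(\mu_\varepsilon)\leq C_P(\mu)+\varepsilon\,,\qquad\Cov(\mu_\varepsilon)=\Cov(\mu)+\varepsilon\,\Id\,.$$
Relative entropy is jointly lower semicontinuous for weak convergence, so that $\cI(t)\leq\liminf_{\varepsilon\to0}\cI_\varepsilon(t)$. We have obtained

\begin{corollary}\label{corgeneral}
Item (3) of Theorem \ref{thmmain}, and hence \eqref{eqintro}, hold for every log-concave probability measure with a density.
\end{corollary}

In particular, let $\delta\leq1/2$ and observe one stationary trajectory at $m$ times spaced by $C_P\log(nm/\delta^2)$. By the chain rule for entropy and Pinsker's inequality, the resulting sample is within total variation distance $\delta$ of $m$ independent draws from $\mu$.

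\section{Mixing time and covariance.}\label{seccov}

\subsection{The result}
Denote by $\sigma_1^2\geq\dots\geq\sigma_n^2$ the eigenvalues of $\Cov(\mu)$. We shall use the solution of the Kannan--Lov\'asz--Simonovits conjecture \cite{BaKa,BKL,SZ} in the following form: there is a universal constant $\kappa\geq1$ such that
\begin{equation}\label{eqKLS}
C_P(\nu)\leq\kappa\,\op{\Cov(\nu)}\qquad\textrm{for every log-concave probability measure }\nu\,.
\end{equation}
Define $\tmix=\inf\{t\,;\,d(t)\leq1/4\}$ and
$$\Theta_*=\max_{1\leq k\leq n}\sigma_k^2\log(k+1)\,,\qquad\Theta=\sum_{k=1}^n\frac{\sigma_k^2}k\,.$$

\begin{theorem}\label{thmcov}
There are universal constants $c,C>0$ such that, for every log-concave probability measure with a density on $\R^n$,
\begin{equation}\label{eqcovent}
\cI(C\,\Theta+t)\leq e^{-t/C_P}\qquad\textrm{for all }t\geq0\,,
\end{equation}
and
$$c\,\Theta_*\leq\tmix\leq C\,\Theta\,.$$
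\end{theorem}

For a Gaussian measure $\cI(t)=-\frac12\sum_k\log(1-e^{-2t/\sigma_k^2})$, so that $\tmix$ is of order $\Theta_*$. One always has $\Theta\leq C\,\Theta_*\log\log(n+2)$, and the two quantities are comparable in the usual situations. Both are of order $\log(n+1)$ in the isotropic case. Both are of order $\sigma_1^2$ if $\sigma_k^2/\sigma_1^2=O((\log k)^{-1-\delta})$ for some $\delta>0$, in which case the mixing time does not depend on the dimension. Splitting the sum at $k=\tr\Cov(\mu)/\sigma_1^2$ also shows that
$$\Theta\leq\sigma_1^2\Big(2+\log\frac{\tr\Cov(\mu)}{\sigma_1^2}\Big)\,.$$
In the isotropic case we can be more explicit.

\begin{corollary}\label{coriso}
If $\mu$ is isotropic and log-concave on $\R^n$, $n\geq3$, then for $0<\delta\leq1/2$,
$$d\Big(\frac12\log n-\log\log n\Big)\geq1-\frac C{\log n}\,,\qquad d\Big(C_P\log\frac n{\delta^2}\Big)\leq\delta\,,$$
where $C_P\leq\kappa$.
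\end{corollary}

So the reflected Brownian motion in any isotropic convex body forgets a typical starting point in a time of exact order $\log n$. Salez \cite{Sal} proved that non-negatively curved diffusions started from a point exhibit cutoff as soon as their mixing time is much larger than $C_P$. The corollary locates this cutoff up to a universal factor.

\subsection{A weak Poincar\'e inequality for matrix fields}
The estimate \eqref{eqZ} treats all directions as if they had variance $\sigma_1^2$. To do better we improve \eqref{eqmatrixgap}, at the price of an additive term that counts the wide directions. For $s>0$ let
$$N(s)=\sum_{k=1}^n\log_+(\sigma_k^2/s)\,.$$

\begin{proposition}\label{propweak}
Assume \eqref{eqreg}. There is a universal constant $K$ such that, for all $s>0$ and all fields $\rho\in H^1(\mu)$ of symmetric matrices with $\op\rho\leq1$,
$$\|\rho\|_2^2\leq K\,s\;\cE(\rho)+4\kappa\,N(s)\,.$$
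\end{proposition}

We shall write $\mu$ as an average of measures
$$\mu_{\theta,R}(dx)\;\propto\;e^{\langle\theta,x\rangle-\frac12\langle Rx,x\rangle}\,\mu(dx)\,,\qquad\theta\in\R^n,\ R\geq0\,,$$
having a small covariance, while keeping $\tr R$ small. The tool is Eldan's stochastic localization \cite{Eld13}, run only in the directions of large variance. Decompositions in the same spirit appear in \cite{Eld20}. Put $M=e^{8\kappa}$.

\begin{lemma}\label{lempin}
Assume in addition that $A\geq\eta\,\Id$ for some $\eta>0$. For every $s>0$ there is a random pair $(\theta,R)$ such that
$$\mu=\E\,\mu_{\theta,R}\,,\qquad\op{\Cov(\mu_{\theta,R})}\leq2Ms\quad\textrm{a.s.}\,,\qquad\E\tr R\leq\frac{2N(s)}{Ms}\,.$$
\end{lemma}
\begin{proof}
Let $\chi:(0,\infty)\to[0,1]$ be smooth, equal to $0$ on $(0,Ms]$ and to $1$ on $[2Ms,\infty)$. Consider
$$d\theta_t=D_t^{1/2}\,dB_t+D_t\,b_t\,dt\,,\qquad dR_t=D_t\,dt\,,\qquad\theta_0=0\,,\ R_0=0\,,$$
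where $b_t$ and $\Sigma_t$ are the mean and the covariance of $\mu_t=\mu_{\theta_t,R_t}$, and $D_t=\chi(\Sigma_t)^2$. The coefficients are smooth in $(\theta,R)$. There is no explosion, since $0\leq R_t\leq t\,\Id$ and the mean of $\mu_{\theta,R}$ is $\eta^{-1}$-Lipschitz in $\theta$. As in \cite{Eld13}, It\^o's formula shows that $\int g\,d\mu_t$ is a martingale for bounded $g$, and that
$$d\Sigma_t=\int(x-b_t)^{\otimes2}\,\langle x-b_t,D_t^{1/2}dB_t\rangle\,\mu_t(dx)-\Sigma_tD_t\Sigma_t\,dt\,.$$

Let $a_1,\dots,a_n$ be the eigenvalues of $\Sigma_t$. In an eigenbasis, the centered third moments of $\mu_t$ are $\sqrt{a_ia_ja_k}\,\Gamma_{ijk}$, where $\Gamma_{ijk}=\int y_iy_jy_k\,d\nu$ and $\nu$ is isotropic and log-concave. Fix $k$ and let $\Gamma_k=(\Gamma_{ijk})_{ij}$. By the Cauchy--Schwarz inequality and \eqref{eqKLS},
$$|\Gamma_k|^4=\Big(\int y_k\langle\Gamma_ky,y\rangle\,d\nu\Big)^2\leq\Var_\nu\big(\langle\Gamma_ky,y\rangle\big)\leq4\kappa\,|\Gamma_k|^2\,.$$
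Thus $\sum_{ij}\Gamma_{ijk}^2\leq4\kappa$ (by \cite{Let} one may even replace $4\kappa$ by $8$).

Choose a smooth non-decreasing $\psi$, equal to $0$ on $(0,s]$ and to $1$ on $[Ms,\infty)$, with $a\psi'(a)\leq1/(4\kappa)$. This is possible because $\log M=8\kappa$. Set $f(a)=\int_0^a\psi(u)\,du/u$, so that $0\leq f(a)\leq\log_+(a/s)$. By It\^o's formula for trace functions (see e.g. \cite[Section 2]{KLnote}), the drift of $\tr f(\Sigma_t)$ is
$$-\sum_k\psi(a_k)\chi(a_k)^2a_k+\frac12\sum_k\chi(a_k)^2a_k\sum_{ij}a_ia_j\,\frac{f'(a_i)-f'(a_j)}{a_i-a_j}\,\Gamma_{ijk}^2\,,$$
the quotient being $f''(a_i)$ when $a_i=a_j$. The first sum equals $\tr(D_t\Sigma_t)$, since $\psi=1$ wherever $\chi\neq0$. For $a>a'$,
$$a\,a'\,\frac{f'(a)-f'(a')}{a-a'}=a'\,\frac{\psi(a)-\psi(a')}{a-a'}-\psi(a')\leq\frac{a'\log(a/a')}{4\kappa\,(a-a')}\leq\frac1{4\kappa}\,,$$
and the bound extends to $a=a'$ by continuity. The drift is therefore at most $-\frac12\tr(D_t\Sigma_t)$. As $f\geq0$, it follows that
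$$\E\int_0^\infty\tr(D_t\Sigma_t)\,dt\leq2\tr f(\Sigma_0)\leq2N(s)\,.$$

Let $\zeta$ be the first time at which $\op{\Sigma_t}\leq2Ms$. Before $\zeta$ we have $\tr(D_t\Sigma_t)\geq2Ms$, so $\zeta$ is almost surely finite. Also $\tr(D_t\Sigma_t)\geq Ms\tr D_t$ at all times, which bounds $\E\tr R_\zeta$. By optional stopping, $(\theta_\zeta,R_\zeta)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propweak}]
Multiplying by a cutoff function and mollifying preserve the bound $\op\rho\leq1$, so we may assume that $\rho$ is smooth and compactly supported. Replacing $V$ by $V+\eta|x|^2/2$ and letting $\eta\to0$ at the end, we may also assume that Lemma \ref{lempin} applies. The potential of $\mu_{\theta,R}$ has Hessian $A+R$, and its Poincar\'e constant is at most $2\kappa Ms$ by \eqref{eqKLS}. The first inequality in \eqref{eqmatrixgap}, written for this measure, gives
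$$\int|\rho|^2\,d\mu_{\theta,R}\leq2\kappa Ms\int\big(|\nabla\rho|^2+\tr(\rho A\rho)+\tr(\rho R\rho)\big)\,d\mu_{\theta,R}\,.$$
Since $\tr(\rho R\rho)\leq\tr R$, taking expectations yields the result with $K=2\kappa M$.
\end{proof}

\subsection{The upper bound}
Assume first \eqref{eqreg}. For $t>0$ the field $S_t\Id$ belongs to $H^1(\mu)$ and has operator norm at most $1$. Recall that $Z(2t)=\|S_t\Id\|_2^2$, so that $Z'(2t)=-\cE(S_t\Id)$. Proposition \ref{propweak} thus gives $Z'\leq-(Z-4\kappa N(s))/(Ks)$, whence
\begin{equation}\label{eqZs}
Z(t+h)\leq4\kappa\,N(s)+Z(t)\,e^{-h/(Ks)}\qquad\textrm{for all }t,h\geq0\,,\ s>0\,.
\end{equation}
Set $\sigma_k=0$ for $k>n$ and, for $j\geq0$,
$$s_j=2^{-j}\sum_{k\leq2^j}\sigma_k^2\,.$$
We have $\sigma_k^2\leq s_j$ for $k>2^j$, and $\log_+u\leq u$, so $N(s_j)\leq2^j$. Exchanging the sums shows that $\sum_js_j\leq2\Theta$.

If $Z(t)\leq16\kappa\,2^j$, then \eqref{eqZs} with $s=s_j$ gives $Z(t+Ks_j\log4)\leq16\kappa\,2^{j-1}$. We start from $Z(0)=n$ and a large enough $j$, and iterate down to $j=0$. This gives $Z(3K\Theta)\leq8\kappa$. By \eqref{eqZ} and \eqref{eqIZ},
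$$\cI(3K\Theta+C_P+t)\leq4\kappa\,e^{-t/C_P}\,.$$
Since $C_P\leq\kappa\sigma_1^2\leq\kappa\Theta$, this proves \eqref{eqcovent} under \eqref{eqreg}.

For a general $\mu$ we use the measures $\mu_\varepsilon$ of Subsection \ref{subsecgeneral}. For small $\varepsilon$ we have $\Theta(\mu_\varepsilon)\leq2\Theta(\mu)$, so \eqref{eqcovent} passes to the limit with $2C$ in place of $C$. The upper bound for $\tmix$ follows from \eqref{eqcovent}, \eqref{eqpinsker} and $C_P\leq\kappa\Theta$.

\subsection{The lower bound}
We may assume that $\mu$ is centered with diagonal covariance. Let $(X_t)$ be the stationary process. The moment estimates below are proved under \eqref{eqreg}. They extend to all $\mu$ by Subsection \ref{subsecgeneral}, since each moment of $\mu_\varepsilon$ stays bounded as $\varepsilon\to0$.

First, $\E(X_t^1-X_0^1)^2=2\langle x_1,x_1-P_tx_1\rangle_\mu\leq2t$. For $t=\sigma_1^2/128$, the event $|X_t^1-X_0^1|\leq\sigma_1/4$ therefore has probability at least $3/4$. Under $\mu\otimes\mu$ the difference of the first coordinates is log-concave with variance $2\sigma_1^2$. Its density is then bounded by $1/(\sqrt2\,\sigma_1)$ (see \cite{Bob}), and the same event has probability less than $0.36$. Hence
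\begin{equation}\label{eqlow1}
\tmix\geq\sigma_1^2/128\,.
\end{equation}

Next fix $k\leq n$, and let $\xi_i(x)=x_i/\sigma_i$ and $F(x,y)=\sum_{i\leq k}\xi_i(x)\xi_i(y)$. Under $\mu\otimes\mu$, $F$ has mean $0$ and variance $k$. On the other hand, Jensen's inequality for the spectral measure of $\xi_i$ gives
$$\E F(X_0,X_t)=\sum_{i\leq k}\langle\xi_i,P_t\xi_i\rangle_\mu\geq\sum_{i\leq k}e^{-t/\sigma_i^2}\geq k\,e^{-t/\sigma_k^2}\,.$$
To bound the variance, note that $F(x,\cdot)$ is Lipschitz with constant $|\xi(x)|/\sigma_k$, where $\xi=(\xi_1,\dots,\xi_k)$. Since $V$ is convex, $P_t(x,\cdot)$ satisfies a Poincar\'e inequality with constant $2t$, and $P_t$ does not increase Lipschitz constants (see \cite{BGL}). The first fact gives
$$\E\Var\big(F(X_0,X_t)\,|\,X_0\big)\leq2tk/\sigma_k^2\,.$$
By the second one, the conditional mean $\Phi=\sum_{i\leq k}\xi_i\,P_t\xi_i$ satisfies $|\nabla\Phi|\leq(|P_t\xi|+|\xi|)/\sigma_k$, so that $\Var_\mu(\Phi)\leq4C_Pk/\sigma_k^2$. Applying Chebyshev's inequality to the event $F\geq\frac k2e^{-t/\sigma_k^2}$ under both laws, we obtain
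\begin{equation}\label{eqlow2}
d(t)\geq1-\frac{4\,e^{2t/\sigma_k^2}}k\Big(1+\frac{2t+4C_P}{\sigma_k^2}\Big)\,.
\end{equation}

Let $k$ achieve the maximum in $\Theta_*$. Then $\sigma_1^2\log2\leq\sigma_k^2\log(k+1)$, and so $C_P/\sigma_k^2\leq\kappa\log_2(k+1)$. With $t=\Theta_*/4$, \eqref{eqlow2} becomes $d(t)\geq1-C\log(k+1)/\sqrt k$. This exceeds $1/4$ when $k$ is larger than a universal $k_0$. If $k\leq k_0$ then $\Theta_*\leq\sigma_1^2\log(k_0+1)$ and we use \eqref{eqlow1}. The proof of Theorem \ref{thmcov} is complete.\qed
\medskip

The first estimate of Corollary \ref{coriso} is \eqref{eqlow2} with $k=n$. The second one follows from \eqref{eqintro} and \eqref{eqpinsker}.

\begin{remark}
Two gaps remain. We do not know whether the upper bound $C_P\log n$ can be replaced asymptotically by the Gaussian value $\frac12C_P\log n$. In view of Remark \ref{remconst}, (H1) alone cannot give this. Nor do we know whether $\tmix\leq C\,\Theta_*$ always holds, which would remove the factor $\log\log n$ from Theorem \ref{thmcov}.
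\end{remark}

\end{document}
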